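\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{ThmA}{Theorem~\ref{ThmIw}}
\newtheorem*{ThmB}{Theorem~\ref{ThmReg}}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\def\dbF{{\mathbb F}}\def\dbG{{\mathbb G}}\def\dbP{{\mathbb P}}
\def\dbR{{\mathbb R}}\def\dbZ{{\mathbb Z}}
\def\calD{{\mathcal D}}\def\calJ{{\mathcal J}}\def\calK{{\mathcal K}}
\def\calL{{\mathcal L}}\def\calO{{\mathcal O}}
\def\tI{{\widetilde I}}\def\tP{{\widetilde P}}\def\tT{{\widetilde T}}
\def\RG{R\Gamma}\def\tw{{\rm tw}}\def\lam{\lambda}\def\sig{\sigma}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Dom}{Dom}\DeclareMathOperator{\Tot}{Tot}

\begin{document}

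\title[Higher cohomology of simple groups over local fields]
{On the higher cohomology of simple groups over local fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a local field of characteristic $p>0$. Let $G$ be the group of $F$-points of an absolutely almost simple simply connected algebraic group, for instance $SL_n(F)$ or the norm one group $SL_1(D)$ of a central division algebra. It is known from work of Moore, Matsumoto, Prasad and Raghunathan that $H^2(G,\dbR/\dbZ)$ has no $p$-torsion. We prove that the continuous cohomology $H^i(G,\dbF_p)$ vanishes in every positive degree, provided that the group splits over a tamely ramified extension. This condition always holds when $p\geq 5$, and it holds for $SL_n(F)$ and $SL_1(D)$ for all $p$. In particular, we determine $H^i(SL_1(D),\dbR/\dbZ)$ for all $i$.
\end{abstract}
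\maketitle

\section{Introduction}

Let $F$ be a nonarchimedean local field with residue field $\dbF_q$ of characteristic $p$. Let $\dbG$ be an absolutely almost simple simply connected group over $F$, and put $G=\dbG(F)$. The continuous cohomology of $G$ is accessible through the action of $G$ on its building. With real coefficients it vanishes in positive degrees (Casselman and Wigner~\cite{CW}), and with finite coefficients of order prime to $p$ it can be read off from finitely many finite groups. The difficult part is the $p$-primary one, because it involves the cohomology of the open pro-$p$ subgroups of $G$.

Most of what is known about this part concerns degree two. For isotropic $\dbG$, the group $H^2(G,\dbR/\dbZ)$ is isomorphic to the group of roots of unity in $F$. This is the outcome of a series of papers including those of Moore~\cite{Mo}, Matsumoto~\cite{Ma}, Prasad and Raghunathan~\cite{PR1} and Prasad and Rapinchuk~\cite{PRp}. The anisotropic groups are the groups $SL_1(D)$, where $D$ is a central division algebra over $F$. For these, Prasad and Raghunathan~\cite{PR2} showed that $H^2(G,\dbR/\dbZ)$ vanishes if $F$ has characteristic $p$. If $F$ is $p$-adic, they obtained a lower bound for its order, and Ershov~\cite{Er2} obtained upper bounds.

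Thus in characteristic $p$ we always have $H^2(G,\dbF_p)=0$. Higher degrees are understood after letting the rank tend to infinity: the $p$-adic $K$-groups of $F$ and $D$ vanish in degrees $\geq 2$, by results of Geisser and Levine~\cite{GeL} and of Hesselholt, Larsen and Lindenstrauss~\cite{HLL}. This says nothing about a fixed group such as $SL_2(F)$ or $SL_1(D)$. Lazard's theory is not available either, and the open pro-$p$ subgroups of $G$ have infinite cohomological dimension. Our main result settles the problem in all degrees at once.

\begin{Theorem}\label{Thmain}
Let $F=\dbF_q((t))$. Assume that $\dbG$ splits over a tamely ramified extension of $F$, and let $G=\dbG(F)$.
\begin{itemize}
\item[(a)] $H^i(G,\dbF_p)=0$ for every $i\geq 1$.
\item[(b)] For every $i\geq 1$ the group $H^i(G,\dbR/\dbZ)$ is finite of order prime to $p$.
\item[(c)] Let $D$ be a central division algebra of degree $d$ over $F$, and let $i\geq 1$. Then $H^i(SL_1(D),\dbR/\dbZ)$ is trivial for even $i$ and cyclic of order $\frac{q^d-1}{q-1}$ for odd $i$.
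\item[(d)] The reduced norm induces an isomorphism $H^*(F^{\times},\dbF_p)\to H^*(D^{\times},\dbF_p)$.
\end{itemize}
\end{Theorem}

The cases $i=1,2$ of (a) are the known ones, and we do not use them. Part (a) fails for compact open subgroups in general; for example, $SL_2(\dbF_3[[t]])$ has a quotient of order $3$. For isotropic $\dbG$ the theorem says that the contributions of the various parahoric subgroups cancel exactly. For $SL_1(D)$ it says that an infinite profinite group with an open pro-$p$ subgroup has the integral cohomology of a cyclic group of order prime to $p$.

There is also a consequence for $p$-adic fields. Let $SL_1^m(D)$ be the $m^{\rm th}$ congruence subgroup of $SL_1(D)$. If $F$ is $p$-adic with ramification index $e$, the nonzero classes in $H^2(SL_1(D),\dbR/\dbZ)$ have inflation depth growing linearly with $e$, apart from small exceptions (see \cite{PR2} and \cite[\S~5]{Er2}). We obtain a qualitative counterpart in each degree.

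\begin{Corollary}\label{Cordepth}
Given $q,d,m$ and $i\geq 1$, there is an integer $e_0$ with the following property. If $D$ is a central division algebra of degree $d$ over a $p$-adic field with residue field $\dbF_q$ and ramification index at least $e_0$, then the inflation map
$$H^i(SL_1(D)/SL_1^m(D),\dbF_p)\to H^i(SL_1(D),\dbF_p)$$
is zero.
\end{Corollary}

We do not determine the cohomology over $p$-adic fields. We also do not decide whether the mod $p$ cohomology of a compact open subgroup of $G$ is finite in each degree (for degree two, see \cite{Er1}).

Let us outline the proof of Theorem~\ref{Thmain}(a). Let $k$ be an algebraic closure of $\dbF_q$. An Iwahori subgroup of $G$ is the group of fixed points of a Frobenius map $\sig$ on a connected pro-algebraic group $I$ over $k$. We enlarge $I$ to $\tI=I\rtimes\dbG_m$, where $\dbG_m$ acts by a loop rotation. Lang's theorem expresses the cohomology of all parahoric subgroups through the rational cohomology of $\tI$ with coefficients in modules built from the regular representation $k[\tI]$.

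We then filter a resolution of $k[\tI]$ by weights, with one layer $N_\mu$ for each character $\mu$ of the maximal torus of $\tI$. The behaviour of $N_\mu$ with respect to the minimal parahoric attached to a simple affine root $\alpha$ depends only on the sign of $\langle\mu,\alpha^\vee\rangle$. The simple affine coroots satisfy a linear relation with positive coefficients, so either all these numbers are zero or both signs occur. When both signs occur, the contribution of $N_\mu$ cancels over the faces of a chamber. The filtration has no first term, but it converges because $\sig$ multiplies loop degrees by $q$. What remains is the rational cohomology of $I$ with trivial coefficients, which we show to be trivial using the symmetry between $t$ and $t^{-1}$.

Several ingredients have precedents. The comparison of finite and algebraic group cohomology goes back to Cline, Parshall, Scott and van der Kallen~\cite{CPSK}. Bendel, Nakano and Pillen~\cite{BNP} combined Lang's theorem with a filtration of the regular representation to study finite Chevalley groups. Filtrations of modules over a Borel subgroup by the length of weights, and their interplay with Demazure functors, are due to van der Kallen~\cite{Ka}. An analogue for Iwahori groups in characteristic zero is in \cite{FKMO}. We use a derived form of such a filtration, for which no vanishing theorem has to be proved. In characteristic zero, Theorem~\ref{ThmIw} below follows from the theorem of Garland and Lepowsky~\cite{GL}. Computing loop group cohomology from the acyclicity of affine flag varieties is a method of Teleman~\cite{Te}.

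\medskip\noindent
{\bf Organization.} In \S~2 we recall how Lang's theorem relates continuous and rational cohomology. In \S~3 we set up loop groups, parahoric subgroups and Demazure functors. In \S~4 we derive Theorem~\ref{Thmain}(a) from two statements about rational cohomology, which are proved in \S~5 and \S~6. The other parts of Theorem~\ref{Thmain} and Corollary~\ref{Cordepth} are proved in \S~7.

\medskip\noindent
{\bf Restrictions on $p$.} The tameness assumption is our only restriction. It holds whenever $\dbG$ is an inner form of a split group. It excludes only wildly ramified outer forms, which exist only for $p=2,3$ and which our method does not cover.

\medskip\noindent
{\bf Basic notations.} Cohomology of a topological group is continuous cohomology. Modules over an affine group scheme over $k$ are rational modules, and all complexes are bounded below. We write $\RG(H,M)$ for the standard cochain complex of $H$ with coefficients in $M$. A {\it weight of a complex} means a weight of its cohomology.

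\section{Rational cohomology and Lang's theorem}

The affine group schemes we consider are inverse limits of smooth algebraic groups. The basic facts on induction and cohomology in \cite[I.3--I.5]{Ja} carry over to them by passing to the limit. In particular, let $H'$ be a closed subgroup of $H$ and $M$ a complex of $H'$-modules. The derived induction $R\Ind_{H'}^H$ is right adjoint to restriction, and
\begin{equation}\label{Shapiro}
\RG(H',M)\simeq\RG(H,R\Ind_{H'}^H M).
\end{equation}
If $H/H'$ is a variety, then $R\Ind_{H'}^HM$ is the cohomology of the associated complex of sheaves on $H/H'$.

A module over $H\times H$ will be called a {\it bimodule}, and we will speak of its first and second actions. The main example is $k[H]$, with
$$((g_1,g_2)f)(x)=f(g_2^{-1}xg_1).$$
Given an endomorphism $\sig$ of $H$ and a bimodule $M$, we let $M^{\tw}$ be the $H$-module obtained by restricting $M$ along $g\mapsto(\sig(g),g)$.

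\begin{Lemma}\label{Lang}
Let $H$ be an inverse limit of connected smooth affine groups defined over $\dbF_q$. Let $\sig$ be its Frobenius map, $H^\sig$ the profinite group of fixed points, and $\chi$ a character of $H$. Then restriction to $H^\sig$ followed by evaluation at $1$ is a quasi-isomorphism
$$\RG(H,k[H]^{\tw}\otimes\chi)\to\RG(H^\sig,\chi).$$
\end{Lemma}
\begin{proof}
Both sides are direct limits over the quotients of finite type, so we may assume that $H$ is algebraic. By Lang's theorem, $g\mapsto g^{-1}\sig(g)$ induces an isomorphism $H^\sig\backslash H\to H$. It identifies $k[H]^{\tw}\otimes\chi$ with $\Ind_{H^\sig}^H\chi$. This induction is exact because $H^\sig\backslash H$ is affine, so \eqref{Shapiro} applies.
\end{proof}

\section{Loop groups and their parahoric subgroups}

In \S\S~3--6 the field $F=\dbF_q((t))$ and the group $\dbG$ are as in Theorem~\ref{Thmain}. Our references for the structure theory are \cite{Ti}, \cite{BT} and \cite{PaR}.

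\subsection{The loop group and its Frobenius map}
The group $\dbG$ is quasi-split over $k((t))$ and splits over $k((u))$, where $u^r=t$ and $p\nmid r$. Let $G_0$ be its split form, with a pinning and corresponding subgroups $T_0\subset B_0$. The loop group $L$ of $\dbG$ over $k$ is given by
$$L(R)=G_0(R((u)))^{\theta}.$$
Here $\theta$ is a pinned automorphism of order $r$, combined with the multiplication of $u$ by a primitive $r^{\rm th}$ root of unity. For inner forms of split groups one has $r=1$ and $u=t$.

Let $T=T_0^\theta$, and let $I\subset L$ be the standard Iwahori subgroup. It consists of the elements of $G_0(R[[u]])^\theta$ whose value at $u=0$ lies in $B_0$. We have $I=T\ltimes U$ with $U$ pro-unipotent. Let $S$ be the set of simple reflections of the affine Weyl group. For $J\subsetneq S$, let $P_J\supseteq I$ be the corresponding parahoric subgroup. The quotient $P_J/I$ is the flag variety of a reductive group, and $P_s/I\cong\dbP^1$ for $s\in S$.

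Let $\xi$ be the barycenter of the alcove of $I$. We regard it as a rational cocharacter of $T$, normalizing the valuation so that $u$ has valuation $1$. Fix an integer $N>0$ such that $N\xi$ is integral. For $a\in\dbG_m$, let $\gamma(a)$ be the automorphism of $L$ which substitutes $a^Nu$ for $u$ and then conjugates by $(N\xi)(a)$. This action defines the Moy--Prasad grading at $\xi$. It fixes $T$, preserves each $P_J$, and contracts $U$ to $1$ as $a\to 0$.

The quasi-split inner form of $\dbG$ corresponds to an endomorphism $\sig_0$ of $L$, which raises the coefficients of Laurent series in $u$ to the power $q$ and then applies a pinned automorphism. By \cite{BT}, $\dbG$ is the twist of this form by an element of length zero in the Iwahori--Weyl group of the adjoint group. Represent this element as $nu^{\nu}$, where $n$ is constant and normalizes $T_0$, and $\nu$ is a cocharacter. Put $\sig={\rm Ad}(nu^\nu)\circ\sig_0$. Then $G=L(k)^\sig$. The map $\sig$ preserves $I$, permutes $S$, and sends $P_J$ to $P_{\sig(J)}$. Both $\sig_0$ and $nu^\nu$ fix $\xi$, so
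$$\sig\circ\gamma(a)=\gamma(a^q)\circ\sig .$$
We can therefore form the groups
$$\tT=T\times\dbG_m,\qquad \tI=I\rtimes\dbG_m,\qquad \tP_J=P_J\rtimes\dbG_m,$$
and extend $\sig$ to them by $a\mapsto a^q$. If $\sig(J)=J$, then Lemma~\ref{Lang} applies to $\tP_J$, and $\tP_J^\sig=K_J\rtimes\dbF_q^\times$, where $K_J=P_J^\sig$ is a parahoric subgroup of $G$.

\subsection{Weights}
Let $X=X(T)\oplus\dbZ$ be the character group of $\tT$. We write $\lam=(\bar\lam,\deg\lam)$ for $\lam\in X$. The simple $\tI$-modules are the one-dimensional modules $k_\lam$. We abbreviate $k_{(0,m)}$ to $k(m)$; this module extends to every $\tP_J$.

\begin{Lemma}\label{negative}
We have $\RG(\tI,k)\simeq k$. If all weights of a complex $M$ have negative degree, then $\RG(\tI,M)\simeq 0$.
\end{Lemma}
\begin{proof}
We have $\RG(\tI,M)\simeq\RG(U,M)^{\tT}$, and all weights of $k[U]/k$ have negative degree.
\end{proof}

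Each $s\in S$ determines a root $\alpha_s\in X$, with $\deg\alpha_s>0$, and a coroot $\alpha_s^\vee$ of $T$. It acts on $X$ by $s\lam=\lam-\langle\lam,\alpha_s^\vee\rangle\alpha_s$. The induced reflections of $X(T)$ generate a finite group. Fix a Euclidean norm on $X(T)\otimes\dbR$ invariant under this group, and write $|\lam|$ for the norm of $\bar\lam$.

Choose a total order $\prec$ on $X$ such that $\lam\prec\mu$ whenever $|\lam|<|\mu|$, and whenever $|\lam|=|\mu|$ and $\deg\lam<\deg\mu$. It has two properties that we need:
\begin{itemize}
\item[(O1)] a weight lying strictly between $\lam$ and $s\lam$ is $\prec\lam$;
\item[(O2)] $s\lam\prec\lam$ if $\langle\lam,\alpha_s^\vee\rangle>0$.
\end{itemize}
For $\mu\in X$ put
$$\Dom(\mu)=\{s\in S:\langle\mu,\alpha_s^\vee\rangle\geq 0\}.$$
The coroots $\alpha_s^\vee$ span the rational cocharacter space of $T$ and satisfy a linear relation with positive coefficients. Hence
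\begin{equation}\label{signs}
\emptyset\neq\Dom(\mu)\neq S\qquad\mbox{whenever }\bar\mu\neq 0.
\end{equation}

\subsection{Demazure functors}
For a complex $M$ of $\tI$-modules, let $\calD_JM$ be the restriction to $\tI$ of $R\Ind_{\tI}^{\tP_J}M$. We compute it using the standard injective resolution of $M$. Then $\calD_J$ is exact on complexes and commutes with direct limits. For $J\subseteq J'$ there are compatible maps $\calD_{J'}M\to\calD_JM$; in particular we have the evaluation map $\epsilon:\calD_JM\to M$. We use two standard facts.
\begin{itemize}
\item[(D1)] If $M$ is restricted from $\tP_J$, then $\epsilon$ is a quasi-isomorphism, and $\RG(\tP_J,M)\simeq\RG(\tI,M)$.
\item[(D2)] If $s_1\cdots s_n$ is a reduced expression for the longest element of the group generated by $J$, then $\calD_J\simeq\calD_{s_1}\cdots\calD_{s_n}$, compatibly with $\epsilon$.
\end{itemize}
By the projection formula, (D1) follows from $\RG(P_J/I,\calO)=k$, and (D2) follows from $R\pi_*\calO=\calO$ for the Bott--Samelson resolution $\pi$ of $P_J/I$. For these see \cite[II.4 and II.14]{Ja}.

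The canonical bundle $\omega$ of $\tP_s/\tI\cong\dbP^1$ is associated with $k_{\alpha_s}$. Put $\calD_s^\vee M=\calD_s(M\otimes k_{\alpha_s})[1]$. If $o$ is the base point of $\dbP^1$, the residue sequence $0\to\omega\to\omega(o)\to k\to 0$ is $\tI$-equivariant. It gives a natural map $\eta:M\to\calD_s^\vee M$ in the derived category.

\begin{Lemma}\label{weights}
Let $s\in S$ and $\lam\in X$.
\begin{itemize}
\item[(a)] The weights of $\calD_sk_\lam$ lie on the segment joining $\lam$ and $s\lam$.
\item[(b)] The weights of the cone of $\eta:k_\lam\to\calD_s^\vee k_\lam$ are $\preceq\lam$. They are $\prec\lam$ if $s\in\Dom(\lam)$.
\item[(c)] The weights of $\calD_sk_{-\lam}$ have the form $-\nu$ with $\nu\preceq\lam$. If $s\notin\Dom(\lam)$, then $\nu\prec\lam$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\alpha=\alpha_s$ and $n=\langle\lam,\alpha^\vee\rangle$. The line bundle associated with $k_\lam$ has degree $-n$. If $n\leq 0$, its cohomology has weights $\lam,\lam+\alpha,\ldots,s\lam$. If $n>0$, its cohomology has the weights $\lam-j\alpha$ with $0<j<n$. This gives (a). Applied to $-\lam$ and combined with (O1) and (O2), it gives (c).

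Applied to $\lam+\alpha$, it shows that for $n<0$ the weights of $\calD_s^\vee k_\lam$ lie strictly between $\lam$ and $s\lam$. For $n\geq 0$, it shows that $\calD_s^\vee k_\lam$ is a module with weights $\lam,\lam-\alpha,\ldots,s\lam$, each of multiplicity one. In this case $\eta$ is injective, because a line bundle of degree $-n-1$ has no sections. Now (b) follows from (O1) and (O2).
\end{proof}

Every $\tI$-module is a union of finite-dimensional submodules, whose composition factors are modules $k_\lam$. So Lemma~\ref{weights} also bounds the weights of $\calD_sM$ and of the cone of $\eta:M\to\calD_s^\vee M$ in terms of the weights of $M$, for any complex $M$.

\section{Reduction to algebraic groups}

Let $\calJ$ be the set of $\sig$-stable proper subsets of $S$. The building of $G$ is contractible, and $G$ acts on it with a closed chamber as fundamental domain. This chamber is a simplex whose faces correspond to the elements $J\in\calJ$. The face $J$ has stabilizer $K_J$, and its dimension is one less than the number of $\sig$-orbits in $S\setminus J$. If $G=SL_1(D)$, then $\sig$ is transitive on $S$ and $\calJ=\{\emptyset\}$.

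Suppose we are given complexes $V_J$ for $J\in\calJ$, with compatible maps $V_{J'}\to V_J$ for $J\subseteq J'$. We denote by $\Tot_JV_J$ the total complex of cellular cochains of the chamber with these coefficients. If all the maps are quasi-isomorphisms, then $\Tot_JV_J\simeq V_\emptyset$. The cochains of the building resolve the trivial module, so Shapiro's lemma gives the usual formula
\begin{equation}\label{building}
\RG(G,C)\simeq\Tot_J\RG(K_J,C)
\end{equation}
for $C$ discrete or $C=\dbR$, with trivial action (compare \cite{CW}).

Fix an integer $m$. For a complex $M$ of bimodules over $\tI$, let $\calD^{(1)}_JM$ and $\calD^{(2)}_JM$ be the results of applying $\calD_J$ with respect to the first and the second action. Define
$$\Theta_J(M)=\RG\bigl(\tI,(\calD_J^{(1)}M)^{\tw}\otimes k(m)\bigr)$$
for any $J\subsetneq S$, and
$$\Theta(M)=\Tot_{J\in\calJ}\Theta_J(M).$$
These functors are exact, preserve quasi-isomorphisms, and commute with direct limits.

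\begin{Lemma}\label{ThetaK}
For $J\in\calJ$ we have $\Theta_J(k[\tI])\simeq\RG(K_J\rtimes\dbF_q^\times,k(m))$, compatibly with the restriction maps.
\end{Lemma}
\begin{proof}
The module $k[\tI]$ is injective for the first action, and inducing it to $\tP_J$ gives $k[\tP_J]$. Thus $\calD_J^{(1)}k[\tI]\simeq k[\tP_J]$ as bimodules, and the maps between different $J$ are restrictions of functions. Since $\sig(J)=J$, the module $k[\tP_J]^{\tw}$ is restricted from $\tP_J$. Hence we have maps
$$\RG(\tI,k[\tP_J]^{\tw}\otimes k(m))\leftarrow\RG(\tP_J,k[\tP_J]^{\tw}\otimes k(m))\to\RG(\tP_J^\sig,k(m)),$$
natural in $J$. They are quasi-isomorphisms by (D1) and Lemma~\ref{Lang}.
\end{proof}

The projection $\tI\to\dbG_m$ embeds $k[\dbG_m]$ in $k[\tI]$ as a sub-bimodule. The next two theorems are proved in \S~5 and \S~6.

\begin{Theorem}\label{ThmIw}
$\RG(\tI,k(m))\simeq 0$ for every $m\neq 0$.
\end{Theorem}

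\begin{Theorem}\label{ThmReg}
For every $m$, the map $\Theta(k[\dbG_m])\to\Theta(k[\tI])$ is a quasi-isomorphism.
\end{Theorem}

\begin{proof}[Proof of Theorem~\ref{Thmain}(a)]
Both actions on $k[\dbG_m]$ extend to every $\tP_J$, and $k[\dbG_m]^{\tw}=\bigoplus_{n\in\dbZ}k((q-1)n)$. By (D1),
$$\Theta(k[\dbG_m])\simeq\bigoplus_{n\in\dbZ}\RG\bigl(\tI,k((q-1)n+m)\bigr).$$
By Lemma~\ref{negative} and Theorem~\ref{ThmIw}, this complex has no cohomology in positive degrees. By Theorem~\ref{ThmReg} and Lemma~\ref{ThetaK}, the same is true of $\Tot_J\RG(K_J\rtimes\dbF_q^\times,k(m))$.

Now take the direct sum over $0\leq m\leq q-2$. The sum of the corresponding modules $k(m)$ is the regular representation of $\dbF_q^\times$, so we obtain $\Tot_J\RG(K_J,k)$. Thus $H^i(G,k)=0$ for $i\geq 1$ by \eqref{building}. Since $\dbF_p$ is a direct summand of $k$, we are done.
\end{proof}

\section{Cohomology of the Iwahori group}

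We use the polynomial loop group $\calL$, given by $\calL(R)=G_0(R[u,u^{-1}])^\theta$, and two of its subgroups. The first is $I^+=\calL\cap I$. The second, $I^-$, consists of the elements of $G_0(R[u^{-1}])^\theta$ whose value at $u=\infty$ lies in the Borel subgroup opposite to $B_0$. All three are affine ind-schemes stable under $\gamma$. The action of $\gamma(a)$ contracts $I^+$ to $T$ as $a\to 0$, and contracts $I^-$ to $T$ as $a\to\infty$.

\begin{Proposition}\label{flag}
The flat quotient sheaves $\calL/I^+$ and $\calL/I^-$ are increasing unions of projective varieties $Y$ with $\RG(Y,\calO)=k$.
\end{Proposition}
\begin{proof}
By symmetry it is enough to treat $I^+$. Consider the Bruhat--Tits group scheme on $\dbP^1$ defined by $G_0$ and $\theta$, with Iwahori level at $0$ and $\infty$. A point of $L/I$ is a torsor under this group scheme together with a trivialization away from $0$. By Heinloth's uniformization theorem \cite[Theorem~1]{He}, any family of such torsors becomes trivial away from $\infty$ after a faithfully flat base change. The two trivializations differ by a point of $\calL$. Hence $\calL/I^+=L/I$.

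Since $\dbG$ is simply connected and tamely ramified, $L/I$ is reduced, and so it is the union of its Schubert varieties. These are normal and have rational singularities. Both facts are proved in \cite{Fa} for split groups and in \cite[Theorems~0.2 and~0.3]{PaR} in general. Each Schubert variety is resolved by an iterated $\dbP^1$-bundle, so it has the stated cohomology.
\end{proof}

\begin{ThmA}
$\RG(\tI,k(m))\simeq 0$ for every $m\neq 0$.
\end{ThmA}
\begin{proof}
By Lemma~\ref{negative} we may assume that $m>0$. For $H=I,I^+,I^-$ or $\calL$, let $\calK(H)$ be the subcomplex of the standard cochain complex consisting of the regular functions $f$ on $H^j$ such that
$$f(\gamma(a)h)=a^mf(h).$$
Since $\dbG_m$ is linearly reductive, $\calK(I)\simeq\RG(\tI,k(m))$.

\smallskip
{\it Step 1: the restriction $\calK(I)\to\calK(I^+)$ is an isomorphism.}
Write $I^+=T\ltimes U^+$. It suffices to compare homogeneous functions of degree $m$ on $U^j$ and on $(U^+)^j$. The action of $\gamma$ contracts both to $1$. So the coordinate ring of $U^j$, and that of any $\gamma$-stable closed subscheme of finite type of $(U^+)^j$, is nonnegatively graded with $k$ in degree zero. Homogeneous functions of degree $m$ are therefore the same as homogeneous functions of degree $m$ on the formal completion at $1$.

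The group generated by $T_0$ and the pinned automorphism is linearly reductive, because $p\nmid r$. Hence the formal completion of $G_0$ at $1$ is equivariantly isomorphic to that of its Lie algebra at $0$. Such an isomorphism identifies the formal completions of $U^+$ and $U$ with those of $\bigoplus_{n>0}\mathfrak u_n$ and $\prod_{n>0}\mathfrak u_n$. Here $\mathfrak u_n$ is the $\gamma$-weight space of weight $n$ in the Lie algebra of $\calL$, which is finite-dimensional. In both cases a homogeneous function of degree $m$ is a polynomial in the coordinates of weight at most $m$, and the claim follows.

\smallskip
{\it Step 2: the restrictions $\calK(\calL)\to\calK(I^\pm)$ are quasi-isomorphisms.}
Let $H$ be one of $\calL,I^+,I^-$. The ind-scheme $H^j$ is the union of a sequence of $\gamma$-stable closed affine subschemes, and the restriction maps on functions of degree $m$ are surjective. By flat descent, $\calK(H)$ therefore computes the cohomology of the line bundle $k(m)$ on the classifying stack of $H\rtimes\dbG_m$.

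Locally in the flat topology, the map
$$B(I^\pm\rtimes\dbG_m)\to B(\calL\rtimes\dbG_m)$$
is a projection $V\times(\calL/I^\pm)\to V$ with $V$ affine. By Proposition~\ref{flag}, $\RG(V\times(\calL/I^\pm),\calO)=\RG(V,\calO)$. Using flat descent again, we see that pullback along this map is an isomorphism on the cohomology of $k(m)$.

\smallskip
{\it Step 3.}
For $h\in (I^-)^j$, the element $\gamma(a)h$ has a limit as $a\to\infty$. So there are no nonzero homogeneous functions of positive degree on $(I^-)^j$, that is, $\calK(I^-)=0$. By Steps 1 and 2, $\calK(I)$ is acyclic.
\end{proof}

\section{A filtration of the regular representation}

Put $A=k[\tI]$. The {\it first} and {\it second} weights of a complex of bimodules are its weights for the first and the second action.

\subsection{The cobar resolution}
Let $A(\lam,\mu)\subset A$ be the subspace of first weight $\lam$ and second weight $-\mu$. Since $U$ raises degrees,
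\begin{equation}\label{directed}
A(\lam,\mu)=0\quad\mbox{unless}\quad\deg\lam\leq\deg\mu .
\end{equation}
For the first action, $E_\mu=\bigoplus_\lam A(\lam,\mu)$ is the injective module $\Ind_{\tT}^{\tI}k_\mu$. For the second action, $E'_\lam=\bigoplus_\mu A(\lam,\mu)$ is an injective module isomorphic to $E_{-\lam}$.

Let $B$ be the cobar resolution of the bimodule $A$ relative to $\tT$. Its terms are
$$B^n=\bigoplus_{(\lam_0,\ldots,\lam_n)}E_{\lam_0}\otimes A(\lam_0,\lam_1)\otimes\cdots\otimes A(\lam_{n-1},\lam_n)\otimes E'_{\lam_n}\qquad(n\geq 0).$$
The first action is on the first tensor factor, and the second action is on the last. The differential is the alternating sum of the maps which apply the comultiplication of $A$ to one tensor factor and project to the summands with matching weights. Each of these maps inserts one new entry into the sequence $(\lam_0,\ldots,\lam_n)$. The augmentation $A\to B^0$ is defined in the same way. The augmented complex has two contracting homotopies, obtained by applying the counit of $A$ to the first or to the last factor.

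For any subset $\Sigma\subseteq X$, let $B_\Sigma$ be the sum of the summands for which some $\lam_i$ belongs to $\Sigma$. It is a subcomplex of bimodules.

\begin{Lemma}\label{BSigma}
The first weights of $B_\Sigma$ lie in $\Sigma$, and its second weights lie in $-\Sigma$.
\end{Lemma}
\begin{proof}
Let $\lam\notin\Sigma$, and consider the part of $B$ of first weight $\lam$. On it, the first contracting homotopy kills the summands with $\lam_0\neq\lam$, and deletes the entry $\lam_0=\lam$ from the others. Thus it preserves $B_\Sigma$ and vanishes on $B^0_\Sigma$. So this part of $B_\Sigma$ is contractible. For second weights, use the other homotopy.
\end{proof}

\begin{Lemma}\label{orth}
Let $Q$ and $N$ be complexes of $\tI$-modules. Suppose that the weights of $Q$ lie in $\Sigma$, and that each term of $N$ is a direct sum of modules $E_\lam$ with $\lam\notin\Sigma$. Then $R\Hom(Q,N)\simeq 0$.
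\end{Lemma}
\begin{proof}
Each term of $N$ is an injective module $\Ind_{\tT}^{\tI}W$, where $W$ has no weights in $\Sigma$. The complex $\Hom_{\tI}(Q,\Ind_{\tT}^{\tI}W)=\Hom_{\tT}(Q,W)$ is acyclic. Since $N$ is bounded below, the lemma follows.
\end{proof}

\subsection{The layers}
For $\mu\in X$ define
$$N_\mu=B_{\{\lam\preceq\mu\}}/B_{\{\lam\prec\mu\}}.$$
This is the sum over the sequences whose smallest entry is $\mu$. By Lemma~\ref{BSigma}, it has the following properties.
\begin{itemize}
\item[(N1)] For the first action, the weights of $N_\mu$ are $\preceq\mu$, and its terms are sums of modules $E_\lam$ with $\lam\succeq\mu$.
\item[(N2)] For the second action, the weights of $N_\mu$ have the form $-\lam$ with $\lam\preceq\mu$, and its terms are sums of modules $E_{-\lam}$ with $\lam\succeq\mu$.
\end{itemize}

\begin{Proposition}\label{layers}
Let $\mu\in X$ and $s\in S$.
\begin{itemize}
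\item[(a)] If $s\in\Dom(\mu)$, then $\epsilon:\calD_s^{(1)}N_\mu\to N_\mu$ is a quasi-isomorphism.
\item[(b)] If $s\notin\Dom(\mu)$, then $\calD_s^{(2)}N_\mu\simeq 0$.
\end{itemize}
\end{Proposition}
\begin{proof}
Write $N=N_\mu$. Each assertion can be checked after forgetting the action that it does not involve.

(a) Let $Q$ be the cone of $\eta:N\to\calD_s^\vee N$. By (N1) and Lemma~\ref{weights}(b), all weights of $Q$ are $\prec\mu$. By (N1) and Lemma~\ref{orth}, the connecting map $Q[-1]\to N$ is zero in the derived category. Hence $N$ is a direct summand of $\calD_s^\vee N$. The latter complex is restricted from $\tP_s$, so its evaluation map is a quasi-isomorphism by (D1). This property passes to direct summands.

(b) By (N2) and Lemma~\ref{weights}(c), all weights of $\calD_sN$ have the form $-\nu$ with $\nu\prec\mu$. By (N2) and Lemma~\ref{orth}, the map $\epsilon:\calD_sN\to N$ is zero in the derived category. Under adjunction, $\epsilon$ corresponds to the identity of $R\Ind_{\tI}^{\tP_s}N$. So this complex is acyclic.
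\end{proof}

\begin{Lemma}\label{twisted}
Let $M$ be a complex of bimodules with $\calD_s^{(2)}M\simeq 0$. If $\sig(s)\in J$, then $\Theta_J(M)\simeq 0$.
\end{Lemma}
\begin{proof}
Put $M'=\calD_J^{(1)}M$. It is a complex of modules over $\tP_{\sig(s)}\times\tI$. We have $\calD_s^{(2)}M'\simeq 0$, because induction for the first action commutes with induction for the second.

Consider the two actions of $\tI$ on $M'$ given by $g\mapsto(\sig(g),g)$ and $g\mapsto(1,g)$. They define isomorphic complexes of sheaves on $\tP_s/\tI$: an isomorphism is induced by
$$(x,v)\mapsto(x,(\sig(x),1)v)\qquad(x\in\tP_s,\ v\in M').$$
Hence $R\Ind_{\tI}^{\tP_s}(M'^{\,\tw})\simeq 0$. As $k(m)$ extends to $\tP_s$, the result follows from \eqref{Shapiro}.
\end{proof}

\begin{Proposition}\label{cancel}
If $\bar\mu\neq 0$, then $\Theta(N_\mu)\simeq 0$.
\end{Proposition}
\begin{proof}
Write $N=N_\mu$ and $Y=\Dom(\mu)$, and let $J\in\calJ$. If $J\subseteq Y$, then $\Theta_J(N)\to\Theta_\emptyset(N)$ is a quasi-isomorphism by Proposition~\ref{layers}(a) and (D2). If $J\not\subseteq Y$, choose $s\in J\setminus Y$. Then $\sig(s)\in J$, so $\Theta_J(N)\simeq 0$ by Proposition~\ref{layers}(b) and Lemma~\ref{twisted}.

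\smallskip
{\it Case 1: $Y$ is not $\sig$-stable.} Then there is $s\notin Y$ with $\sig(s)\in Y$. By Proposition~\ref{layers} and Lemma~\ref{twisted},
$$\Theta_\emptyset(N)\simeq\Theta_{\{\sig(s)\}}(N)\simeq 0.$$
So $\Theta_J(N)\simeq 0$ for all $J\in\calJ$.

\smallskip
{\it Case 2: $Y$ is $\sig$-stable.} The terms with $J\subseteq Y$ form a subcomplex of $\Theta(N)$ with acyclic quotient. By \eqref{signs}, $Y$ contains a $\sig$-orbit $O$, and every $\sig$-stable subset of $Y$ belongs to $\calJ$. Hence the indices $J\subseteq Y$ fall into pairs $\{J_0,J_0\cup O\}$ with $J_0\subseteq Y\setminus O$. For each pair, $\Theta_{J_0\cup O}(N)\to\Theta_{J_0}(N)$ is a quasi-isomorphism. The subcomplex has a finite filtration whose quotients are shifted cones of these maps, so it is acyclic.
\end{proof}

\subsection{Convergence}
The order $\prec$ is not a well-ordering, so Proposition~\ref{cancel} is not sufficient by itself. For a real number $\rho>0$ and $n\in\dbZ$, put
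$$\Sigma_{<\rho}=\{\lam:|\lam|<\rho\},\qquad
\Sigma_{\rho,n}=\Sigma_{<\rho}\cup\{\lam:|\lam|=\rho,\ \deg\lam\leq n\}.$$
These are initial segments of $X$.

\begin{Lemma}\label{tail}
Fix $\rho>0$. If $n$ is sufficiently negative, then
$$\Theta(B_{\Sigma_{\rho,n}}/B_{\Sigma_{<\rho}})\simeq 0.$$
\end{Lemma}
\begin{proof}
Let $M$ be the quotient in question, and let $(a,b)$ be a weight of $M$ for $\tT\times\tT$. By Lemma~\ref{BSigma}, $|a|\leq\rho$. The weight $(a,b)$ occurs in a summand indexed by a sequence $(\lam_0,\ldots,\lam_j)$ having an entry of degree at most $n$. By \eqref{directed},
$$\deg a\leq\deg\lam_0\leq\cdots\leq\deg\lam_j\leq-\deg b.$$
Therefore $\deg a\leq n$ and $\deg a+\deg b\leq 0$.

By Lemma~\ref{weights}(a), the functor $\calD_s$ does not increase norms of weights. On weights of norm at most $\rho$, it changes degrees by a bounded amount. So by (D2) there is a constant $c$, independent of $n$ and $J$, with the following property: each weight of $\calD_J^{(1)}M$ has the form $(a',b)$ with $\deg a'\leq\deg a+c$, for some weight $(a,b)$ of $M$.

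Since $\sig$ multiplies degrees by $q$, the corresponding weight of the complex $(\calD_J^{(1)}M)^{\tw}\otimes k(m)$ has degree
$$q\deg a'+\deg b+m\leq(q-1)\deg a+qc+m\leq(q-1)n+qc+m.$$
This is negative when $n$ is sufficiently negative. Then $\Theta_J(M)\simeq 0$ for all $J$ by Lemma~\ref{negative}.
\end{proof}

Finally, let $\Sigma_0=\{\lam:\bar\lam=0\}$. The augmentation $A\to B^0$ maps $k[\dbG_m]$ into $B_{\Sigma_0}$.

\begin{Lemma}\label{zero}
The map $k[\dbG_m]\to B_{\Sigma_0}$ is a quasi-isomorphism.
\end{Lemma}
\begin{proof}
We use only the first action. For $n\in\dbZ$, apply $R\Hom(k(n),-)$ to
$$k[\dbG_m]\to B_{\Sigma_0}\to B\simeq A.$$
The second map becomes a quasi-isomorphism, by Lemma~\ref{orth} applied to $B/B_{\Sigma_0}$. So does the composite. Indeed, $R\Hom(k(n),A)$ is one-dimensional, spanned by the embedding of $k(n)$ in $k[\dbG_m]$. The same is true of $R\Hom(k(n),k[\dbG_m])$, by Lemma~\ref{negative} and Theorem~\ref{ThmIw}.

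Hence the cone $Q$ of the first map satisfies $R\Hom(k(n),Q)\simeq 0$ for all $n$. By Lemma~\ref{BSigma}, the weights of $Q$ lie in $\Sigma_0$. If $Q$ were not acyclic, its lowest nonzero cohomology module would contain some $k(n)$ as a submodule. This is a contradiction.
\end{proof}

\begin{ThmB}
For every $m$, the map $\Theta(k[\dbG_m])\to\Theta(k[\tI])$ is a quasi-isomorphism.
\end{ThmB}
\begin{proof}
By Lemma~\ref{zero}, we have to show that $\Theta(B/B_{\Sigma_0})\simeq 0$. Fix $\rho>0$. For $n\leq n'$, the set $\Sigma_{\rho,n'}\setminus\Sigma_{\rho,n}$ is finite. So $B_{\Sigma_{\rho,n'}}/B_{\Sigma_{\rho,n}}$ has a finite filtration with quotients $N_\mu$, where $|\mu|=\rho$. Taking $n$ sufficiently negative and combining Proposition~\ref{cancel} with Lemma~\ref{tail}, we get
$$\Theta(B_{\Sigma_{\rho,n'}}/B_{\Sigma_{<\rho}})\simeq 0\quad\mbox{for all }n'.$$
Passing to the direct limit over $n'$ shows that $\Theta$ kills $B_{\{|\lam|\leq\rho\}}/B_{\Sigma_{<\rho}}$.

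The norms of weights form a discrete set. By induction, $\Theta$ kills $B_{\{|\lam|\leq\rho\}}/B_{\Sigma_0}$ for every $\rho$. These complexes exhaust $B/B_{\Sigma_0}$, and the proof is complete.
\end{proof}

\begin{Remark}
For $G=SL_1(D)$, only Case 1 of Proposition~\ref{cancel} occurs, because $\sig$ is transitive on $S$. Every layer with $\bar\mu\neq 0$ then contributes zero by itself, and the building plays no role.
\end{Remark}

\section{Other coefficients and division algebras}

\begin{proof}[Proof of Theorem~\ref{Thmain}(b)]
Let $i\geq 1$. Compact groups have no real cohomology in positive degrees, so $H^i(G,\dbR)=H^{i+1}(G,\dbR)=0$ by \eqref{building}. Since $G$ is totally disconnected, continuous cochains lift from $\dbR/\dbZ$ to $\dbR$. Hence $H^i(G,\dbR/\dbZ)\cong H^{i+1}(G,\dbZ)$.

In the spectral sequence of \eqref{building} for $C=\dbZ$, the bottom row is the cochain complex of a simplex. So $H^{i+1}(G,\dbZ)$ has a finite filtration by subquotients of the groups $\bigoplus_JH^j(K_J,\dbZ)$ with $j\geq 1$. These are torsion groups. Their prime-to-$p$ parts are finite, because $K_J$ has an open normal pro-$p$ subgroup. By part (a), multiplication by $p$ is injective on $H^{i+1}(G,\dbZ)$. Thus this group is finite of order prime to $p$.
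\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thmain}(c) and (d)]
We may assume that $d\geq 2$. The group $G=SL_1(D)$ is an extension of a cyclic group $\Delta$ of order $\frac{q^d-1}{q-1}$ by the pro-$p$ group $SL_1^1(D)$ (see \cite[\S~4]{Er2}). So for $i\geq 1$, the prime-to-$p$ part of $H^{i+1}(G,\dbZ)$ is $H^{i+1}(\Delta,\dbZ)$. The $p$-part is trivial by (b). This proves (c).

Let $O_F$ and $O_D$ be the rings of integers of $F$ and $D$. The reduced norm maps $O_D^\times$ onto $O_F^\times$ with kernel $G$. By (a) and the Hochschild--Serre spectral sequence, it induces an isomorphism $H^*(O_F^\times,\dbF_p)\to H^*(O_D^\times,\dbF_p)$. It also induces an isomorphism $D^\times/O_D^\times\to F^\times/O_F^\times\cong\dbZ$. Comparing the long exact sequences for these two extensions of $\dbZ$ gives (d).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cordepth}]
There are finitely many central division algebras $D'$ of degree $d$ over $\dbF_q((t))$. For each of them, $H^i(SL_1(D'),\dbF_p)$ is the direct limit of the finite groups $H^i(SL_1(D')/SL_1^n(D'),\dbF_p)$, and it vanishes by Theorem~\ref{Thmain}(a). So there is $e_0$ with $de_0\geq m$ such that, for all these $D'$, inflation from level $m$ to level $de_0$ is zero on $H^i$.

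Now let $F$ be $p$-adic with residue field $\dbF_q$, ramification index at least $e_0$ and uniformizer $\tau$. Then $O_F/\tau^{e_0}O_F\cong\dbF_q[t]/(t^{e_0})$, with $\tau$ corresponding to $t$. Write $D$ as the cyclic algebra defined by $\tau$ and the unramified extension of degree $d$. Let $D'$ be the algebra over $\dbF_q((t))$ with the same Hasse invariant. The two cyclic presentations give an isomorphism
$$O_D/\tau^{e_0}O_D\cong O_{D'}/t^{e_0}O_{D'},$$
compatible with the filtrations and with the reduced norms modulo $\tau^{e_0}$ and $t^{e_0}$.

By \cite[Lemma~5]{Ri}, the reduced norm maps $1+\tau^{e_0}O_D$ onto $1+\tau^{e_0}O_F$. Hence $SL_1(D)/SL_1^{de_0}(D)$ is the group of units of norm one in $O_D/\tau^{e_0}O_D$, and similarly for $D'$. So the two groups have isomorphic congruence quotients of level $de_0$, compatibly with the projections to level $m$. The inflation map in the corollary factors through level $de_0$, and is therefore zero.
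\end{proof}

\begin{thebibliography}{FKMO}

\bibitem[BNP]{BNP} C. Bendel, D. Nakano, C. Pillen,
{\it On the vanishing ranges for the cohomology of finite groups of Lie type.}
Int. Math. Res. Not. (2011), no. 12, 2817--2866.

\bibitem[BT]{BT} F. Bruhat, J. Tits,
{\it Groupes alg\'ebriques sur un corps local. Chapitre III. Compl\'ements et applications \`a la cohomologie galoisienne.}
J. Fac. Sci. Univ. Tokyo Sect. IA Math. 34 (1987), 671--698.

\bibitem[CW]{CW} W. Casselman, D. Wigner,
{\it Continuous cohomology and a conjecture of Serre's.}
Invent. Math. 25 (1974), 199--211.

\bibitem[CPSK]{CPSK} E. Cline, B. Parshall, L. Scott, W. van der Kallen,
{\it Rational and generic cohomology.}
Invent. Math. 39 (1977), 143--163.

\bibitem[Er1]{Er1} M. Ershov,
{\it Finite presentability of $SL_1(D)$.}
Israel J. Math. 158 (2007), 297--347.

\bibitem[Er2]{Er2} M. Ershov,
{\it On the second cohomology of the norm one group of a $p$-adic division algebra}
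(with an appendix by M. Ershov and T. Weigel).
Michigan Math. J. 72 (2022), 261--330.

\bibitem[Fa]{Fa} G. Faltings,
{\it Algebraic loop groups and moduli spaces of bundles.}
J. Eur. Math. Soc. 5 (2003), 41--68.

\bibitem[FKMO]{FKMO} E. Feigin, A. Khoroshkin, I. Makedonskyi, D. Orr,
{\it Peter--Weyl theorem for Iwahori groups and highest weight categories.}
Preprint, 2023.

\bibitem[GL]{GL} H. Garland, J. Lepowsky,
{\it Lie algebra homology and the Macdonald--Kac formulas.}
Invent. Math. 34 (1976), 37--76.

\bibitem[GeL]{GeL} T. Geisser, M. Levine,
{\it The $K$-theory of fields in characteristic $p$.}
Invent. Math. 139 (2000), 459--493.

\bibitem[He]{He} J. Heinloth,
{\it Uniformization of $\mathcal G$-bundles.}
Math. Ann. 347 (2010), 499--528.

\bibitem[HLL]{HLL} L. Hesselholt, M. Larsen, A. Lindenstrauss,
{\it On the $K$-theory of division algebras over local fields.}
Invent. Math. 219 (2020), 281--329.

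\bibitem[Ja]{Ja} J. C. Jantzen,
{\it Representations of algebraic groups.}
Second edition. American Mathematical Society, Providence, 2003.

\bibitem[Ka]{Ka} W. van der Kallen,
{\it Longest weight vectors and excellent filtrations.}
Math. Z. 201 (1989), 19--31.

\bibitem[Ma]{Ma} H. Matsumoto,
{\it Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es.}
Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 1--62.

\bibitem[Mo]{Mo} C. C. Moore,
{\it Group extensions of $p$-adic and adelic linear groups.}
Publ. Math. IH\'ES 35 (1968), 157--222.

\bibitem[PaR]{PaR} G. Pappas, M. Rapoport,
{\it Twisted loop groups and their affine flag varieties.}
Adv. Math. 219 (2008), 118--198.

\bibitem[PR1]{PR1} G. Prasad, M. S. Raghunathan,
{\it Topological central extensions of semisimple groups over local fields I, II.}
Ann. of Math. (2) 119 (1984), 143--201 and 203--268.

\bibitem[PR2]{PR2} G. Prasad, M. S. Raghunathan,
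{\it Topological central extensions of $SL_1(D)$.}
Invent. Math. 92 (1988), 645--689.

\bibitem[PRp]{PRp} G. Prasad, A. Rapinchuk,
{\it Computation of the metaplectic kernel.}
Publ. Math. IH\'ES 84 (1996), 91--187.

\bibitem[Ri]{Ri} C. Riehm,
{\it The norm 1 group of a $\mathfrak p$-adic division algebra.}
Amer. J. Math. 92 (1970), 499--523.

\bibitem[Te]{Te} C. Teleman,
{\it Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve.}
Invent. Math. 134 (1998), 1--57.

\bibitem[Ti]{Ti} J. Tits,
{\it Reductive groups over local fields.}
Proc. Sympos. Pure Math. 33, Part 1 (1979), 29--69.

\end{thebibliography}
\end{document}
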